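\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bN}{\mathbf N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sloc}{\mathcal S^{\mathrm{loc}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
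\newcommand{\Wqt}{\mathbf W_{q,t}(\g)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\lev}{lev}

\title[The quantum $q$-Langlands correspondence in all types]{Deformed $W$-algebras and the quantum $q$-Langlands correspondence in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For simply-laced $\g$, Aganagic, Frenkel and Okounkov expressed the conformal blocks of the deformed $W$-algebra $\Wqt$ through solutions of qKZ equations.
We establish such a correspondence for every simple Lie algebra and for both families of screening currents.
For one family the required difference system was unknown, and Frenkel, Hernandez and Reshetikhin asked whether it exists.
We show that it is the qKZ system of a simply-laced algebra, with boundary condition twisted by a diagram automorphism.
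The correspondence is an isomorphism given by rational covectors.
We then specialize the new system at two classical limits of $\Wqt$. This gives commuting Hamiltonians governed by the folded Bethe equations and by the Bethe equations of the Langlands dual affine algebra.
\end{abstract}
\subjclass[2020]{Primary 17B37, 17B69; Secondary 81R10, 82B23}
\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{A short history of the correspondence}
Frenkel and Reshetikhin \cite{FR} attached a deformed $W$-algebra $\Wqt$ to each simple Lie algebra $\g$. It is cut out of a Heisenberg algebra by two families of screening currents $S_i^\pm(x)$. Let $r$ be the lacing number of $\g$ and $\epsilon=e^{\pi\sqrt{-1}/r}$. They observed that the limits $t\to1$, $q\to1$ and $q\to\epsilon$ lead to Bethe Ansatz formulas, of three different kinds when $r>1$.
Recently, Assakaf \cite{As} constructed many of the conjectured generating fields of $\Wqt$, with a view to studying its classical limits. His screening operators are defined on the vacuum Fock module. On other Fock modules, the integrals of products of screening currents and vertex operators are the \emph{conformal blocks} of $\Wqt$. They are the subject of this paper.

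The \emph{quantum $q$-Langlands correspondence} of Aganagic, Frenkel and Okounkov \cite{AFO} is an identity
\begin{equation}\label{slogan}
\text{conformal block of }\Wqt=\langle\,\text{covector},\ \text{solution of qKZ}\,\rangle ,
\end{equation}
where qKZ stands for the quantum Knizhnik--Zamolodchikov equations of \cite{IFR}. They proved it for simply-laced $\g$, using the quantum $K$-theory of quiver varieties. In the other types they conjectured it, with the currents $S_i^+$ and the qKZ equations of $\widehat{{}^L\g}$.

Frenkel, Hernandez and Reshetikhin \cite{FHR} then found that the limit $q\to1$ is governed by \emph{folded} Bethe equations, which differ from those of the usual spin chains. They concluded that the qKZ system in \eqref{slogan} has to be modified, and left the existence of a modified system as an open question \cite[Section 1.6]{FHR}. They also predicted an integrable model with the folded Bethe equations, whose spaces of states have the size of modules over the twisted algebra $U_t({}^L\widehat\g)$.

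\subsubsection*{The folded qKZ equations}
Let $\fa$ be the simply-laced Lie algebra with a diagram automorphism $\sigma$ of order $r$ such that $\fa^\sigma={}^L\g$. Thus $\fa=\g$ if $r=1$, and otherwise
\begin{equation}\label{table}
\begin{array}{c|cccc}
\g&B_\ell&C_\ell&F_4&G_2\\\hline
\fa&A_{2\ell-1}&D_{\ell+1}&E_6&D_4
\end{array}
\end{equation}
In types $B$ and $C$ this is not the algebra folded in \cite{AFO,FHR}, whose fixed subalgebra is $\g$.

A qKZ operator carries one tensor factor around a circle, through $R$-matrices and a diagonal operator $\kappa$. We take the $R$-matrices of the \emph{untwisted} algebra $U_{t^{-1}}(\widehat\fa)$ and the step $q^2$, and we replace $\kappa$ by $\kappa\sigma$. A fundamental module therefore changes its label $j$ to $\sigma(j)$ at each turn. We call the result the \emph{folded qKZ equations} (Definition~\ref{defqkz}). Our main result is the following.

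\begin{thmA}[Theorem~\ref{main}]
Let $q$, $t$ and the positions of the vertex operators be generic, and let the twist $\kappa$ be formal. For every simple Lie algebra $\g$:
\begin{enumerate}
\item the space of conformal blocks of $\Wqt$ built from the $S_i^+$ is isomorphic to the space of solutions of the folded qKZ equations;
\item the space of conformal blocks built from the $S_i^-$ is isomorphic to the space of solutions of the ordinary qKZ equations of $U_{q^{-1}}(\widehat\g)$.
\end{enumerate}
In both cases each matrix element of a block is given by \eqref{slogan}, with a covector rational in $\kappa$ and in the positions.
\end{thmA}

In particular, the number of blocks in (1) is a weight multiplicity for $U_t({}^L\widehat\g)$ (Corollary~\ref{count}). It can differ from the multiplicity for $U_t(\widehat{{}^L\g})$, so a modification of the conjecture of \cite{AFO} is indeed necessary.

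\subsubsection*{The classical limits}
When $q$ is a root of unity, a suitable number of turns brings each position back to itself. This produces operators $\cH_k$ on a tensor product $V$ of fundamental $U_{t^{-1}}(\widehat\fa)$-modules.

\begin{thmB}[Theorem~\ref{bethe}]
At $q=1$ and at $q=\epsilon$, the space $V$ carries commuting Baxter polynomials, and the $\cH_k$ are explicit ratios of their values. The nondegenerate points of their joint spectrum are exactly the nondegenerate solutions of the folded Bethe equations if $q=1$, and of the Bethe equations of $U_t({}^L\widehat\g)$ if $q=\epsilon$. Each such solution has a one-dimensional eigenspace, spanned by an explicit Bethe vector.
\end{thmB}

Theorems A and B answer the question of \cite{FHR}. They also place the folded and the twisted Bethe equations in one family, acting on one space of states.

\subsubsection*{Method and related work}
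Our proofs use no geometry. The main input is the theory of weight functions of Enriquez, Khoroshkin and Pakuliak \cite{EKP}. Deducing qKZ from the coproduct rule for weight functions is the classical method of \cite{Re,TV1}. For quiver varieties, integral solutions are given in \cite{AO} and rational covectors in \cite{Sm,AO}. A geometric treatment of ordinary qKZ equations for critical loci is announced in \cite{COZZ}.

We work in the shuffle algebra of \cite{En}. Describing simple modules by residues of shuffle elements is close to Negu\c t's construction \cite{Ne}, and a folding of shuffle algebras corresponding to our case $q=\epsilon$ appears in \cite{NW}. The algebra $\fa$ is suggested by the description of fixed loci in quiver varieties due to Henderson and Licata \cite{HL}. Twists by diagram automorphisms occur for traces of intertwiners in \cite{ES}. Eigenvectors for difference equations with root-of-unity step are studied in \cite{TV2}.

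\subsubsection*{Structure of the paper}
Section~\ref{s2} defines the twisted qKZ equations and collects what we need about weight functions. Section~\ref{s3} defines the conformal blocks. Section~\ref{s4} gives a complete set of integral solutions of the equations. Theorem A is proved in Section~\ref{s5} and Theorem B in Section~\ref{s6}. Section~\ref{s7} discusses what remains open.

\section{The algebra $U_v(L\fa)$ and its weight functions}\label{s2}

In this section, we set up notation that covers both families of screening currents.

Let $I=\{1,\dots,\ell\}$ be the set of nodes of $\g$ and $C_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$. Put $r_i=r$ if $\alpha_i$ is long and $r_i=1$ otherwise. Until Section~\ref{s6}, $q$ and $t$ are algebraically independent complex numbers with $|q|,|t|<1$. We fix a sign $\pm$ and the following data:
\begin{align*}
+&:\quad(\fa,\sigma)\text{ as in \eqref{table}},& v&=t^{-1},& p^{1/2}&=q;\\
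-&:\quad(\fa,\sigma)=(\g,\mathrm{id}),& v&=q^{-1},& p^{1/2}&=t.
\end{align*}
Let $J$ be the set of nodes of $\fa$ and $(d_{ij})$ its symmetrized Cartan matrix, with $\min d_{ii}=2$. Put $d'_{ij}=-\delta_{ij}d_{ii}/2$.

We identify $I$ with a connected subdiagram of $J$ meeting each $\sigma$-orbit once. The orbit of $i\in I$ has $\nu_i$ elements, where $\nu_i=r_i$ for the sign $+$ and $\nu_i=1$ for the sign $-$. Put $\nu_{ij}=\min(\nu_i,\nu_j)$, $p_i=p^{\nu_i}$ and $p_{ij}=p^{\nu_{ij}}$. Inspection of the diagrams gives, for $i,j\in I$,
\begin{equation}\label{fold}
d_{i,\sigma^mj}=\begin{cases}d_{ij}&\text{if }\nu_{ij}\mid m,\\0&\text{otherwise,}\end{cases}
\end{equation}
and the same holds for $d'$.

\begin{notation}
Let $X=J\times\C^\times$. A point of $X$ has a \emph{colour} in $J$ and a coordinate; we use the same letter for the point and its coordinate. Define $\tau(i,x)=(\sigma i,px)$. For $x,y\in X$ of colours $i,j$, set
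$$g(x,y)=\frac{v^{-d_{ij}}x-y}{x-v^{-d_{ij}}y},\qquad \psi(x,y)=\frac{v^{-d'_{ij}}x-y}{x-v^{-d'_{ij}}y}.$$
Both functions are invariant under $\tau\times\tau$, and $g(x,y)g(y,x)=1$.

Let $\cO_N$ be the ring of Laurent polynomials on $X^N$ and $\Lambda_N$ its subring of symmetric ones. The latter is generated by the sums $\sum_a\chi(x_a)$ with $\chi\in\cO_1$. For functions $F$ on $X^N$ and $\chi$ on $X$, we write
$$[\chi]F=\chi(x_1)\cdots\chi(x_N)\,F,\qquad F^\tau=F(\tau x_1,\dots,\tau x_N).$$
For $\bN=(N_i)\in\N^I$ and $N=\sum N_i$, let $X^\bN\subset X^N$ consist of the points having $N_i$ colours in the orbit of $i$, for each $i$.

Let $\kappa_i$ $(i\in I)$ be formal variables and $\KK$ the fraction field of $\C[[\kappa_i]]_{i\in I}$. We regard $\kappa$ as the function on $X$ equal to $\kappa_i$ on the colours in the orbit of $i$.
\end{notation}

\subsection{The qKZ equations twisted by $\sigma$}
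The quantum loop algebra $U=U_v(L\fa)$ is generated by the modes of currents $e(x)$, $f(x)$, $\phi^\pm(x)$. For $x$ of colour $i$ we write $f(x)=\sum_kf_{i,k}x^{-k}$, and likewise for $e$. After rescaling $e$, its relations include
\begin{gather}
(x-v^{-d_{ij}}y)f(x)f(y)=(v^{-d_{ij}}x-y)f(y)f(x),\label{ff}\\
\phi^\pm(x)f(y)=g(x,y)f(y)\phi^\pm(x),\quad [e(x),f(y)]=\delta_{ij}\delta(x/y)\big(\phi^+(x)-\phi^-(x)\big),\label{ef}
\end{gather}
where $g$ is expanded at $x^{\pm1}=\infty$. Tensor products are formed with the standard coproduct, given on Chevalley generators by $\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=1\otimes F_i+F_i\otimes K_i^{-1}$.

For $\chi\in\cO_1$, let $f_\chi$ be the constant term of $\chi(x)f(x)$, summed over the colours, and define $e_\chi$ in the same way. For $u=\chi_1(x_1)\cdots\chi_m(x_m)$ put $f_u=f_{\chi_1}\cdots f_{\chi_m}$, and extend linearly to $u\in\cO_m$. The matrix $(v^{kd_{ij}}-v^{-kd_{ij}})$ is invertible for $k\ne0$. Hence suitable combinations $h_{i,k}$ of the modes of $\log\phi^\pm$ satisfy
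\begin{equation}\label{hf}
[h_{i,k},f_{j,l}]=\delta_{ij}f_{j,k+l}.
\end{equation}
We let $h_{i,0}$ be a grading operator with the same property.

For $z\in X$, the fundamental module $V(z)$ is the simple module with a highest vector $\Omega$ on which $\phi^\pm(x)$ acts by $\psi(x,z)$. By loop rotation, its underlying space depends only on the colour of $z$. For $z=(z_1,\dots,z_n)\in X^n$ put
$$V(z)=V(z_1)\otimes\dots\otimes V(z_n),\qquad\psi_z(x)=\prod_k\psi(x,z_k).$$
If $z_k/z_l\notin v^\Z$ for $k\ne l$, then $V(z)$ is simple with highest weight $\psi_z$ \cite[Section 6]{FM}. We call $z$ \emph{generic} if $z_k/z_l\notin v^\Z p^\Z$ for $k\ne l$. Let $V(z)[\bN]$ be the span of the vectors $f_u\Omega$ with $u$ supported on $X^\bN$. The operator $\kappa$ acts on it by $\prod\kappa_i^{N_i}$.

Let $R(z_l,z_k)$ be the isomorphism $V(z_l)\otimes V(z_k)\to V(z_k)\otimes V(z_l)$ preserving highest vectors, followed by the flip. It is rational in $z_l/z_k$. The substitution $x\mapsto\tau x$ in the currents is an automorphism of $U$, which permutes the Chevalley generators up to scalars. For $z\in X$ it gives a linear isomorphism
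$$\sigma:V(z)\to V(\tau z),\qquad\sigma\Omega=\Omega,\qquad\sigma f(x)=f(\tau x)\sigma .$$

\begin{defi}\label{defqkz}
Let $\tau_k$ denote $\tau$ applied to $z_k$. Fix a generic $z^0\in X^n$, and let $L$ be its orbit under the group generated by the $\tau_k$. The \emph{$\sigma$-twisted qKZ equations} are
\begin{equation}\label{qkz}
\Psi(\tau_kz)=\cK_k(z)\Psi(z),\qquad 1\le k\le n,
\end{equation}
where
\begin{multline*}
\cK_k(z)=R_{k+1,k}(z_{k+1},\tau z_k)\cdots R_{n,k}(z_n,\tau z_k)\\
\times(\kappa\sigma)_k\;R_{1,k}(z_1,z_k)\cdots R_{k-1,k}(z_{k-1},z_k).
\end{multline*}
We denote by $\Sol[\bN]$ the $\KK$-space of solutions $\Psi(z)\in V(z)[\bN]\otimes\KK$, $z\in L$.
\end{defi}

For the sign $-$ these are the ordinary qKZ equations. For the sign $+$ they are the \emph{folded qKZ equations}. If $z_k$ has colour $j\in I$, then $r_j$ successive steps restore this colour. They give an equation of step $q^{2r_j}$ on a fixed vector space.

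\subsection{The shuffle algebra}
The group $\mathfrak S_N$ acts on meromorphic functions on $X^N$, and on their germs, by
$$\big((a\ a{+}1)H\big)(x)=g(x_a,x_{a+1})\,H(\dots,x_{a+1},x_a,\dots).$$
We call the invariants \emph{$g$-symmetric}, and put $\Sym H=\sum_{\pi\in\mathfrak S_N}\pi H$. The $g$-symmetric functions form an associative algebra for the product
\begin{equation}\label{shuffle}
F*G=\sum_{A\sqcup B}F(x_A)\,G(x_B)\prod_{a\in A,\ b\in B,\ b<a}g(x_b,x_a).
\end{equation}
In this algebra $\chi_1*\dots*\chi_N=\Sym\big(\chi_1(x_1)\cdots\chi_N(x_N)\big)$. Let $\cS=\bigoplus_N\Sym\cO_N$ be the subalgebra generated by $\cO_1$, and $\cS_+$ its part with $N>0$. Let $\Sloc$ be the subalgebra generated by all rational functions on $X$. Both $\cS$ and $\Sloc$ are stable under multiplication by the $\Lambda_N$.

For $\chi\in\cO_1$ and $F\in\Sloc$ in $N\ge1$ variables, set
$$\partial_\chi F=\sum_{c\in X}\Res_{x_N=c}\ \chi(x_N)F\,\frac{dx_N}{x_N}.$$
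The other variables are kept generic, so only the poles at constant points contribute. Put $\partial_\chi1=0$. For $u=\chi_1(x_1)\cdots\chi_m(x_m)$ put $\partial_u=\partial_{\chi_1}\cdots\partial_{\chi_m}$, and extend linearly.

\begin{lem}\label{partial}
The operators $\partial_\chi$ preserve $\Sloc$, and $\partial_\chi(s*F)=s*\partial_\chi F$ for $s\in\cS$. Their common kernel in $\Sloc$ is $\cS$.
\end{lem}
\begin{proof}
In $\chi_1*\dots*\chi_N$, the terms in which $x_N$ is the argument of $\chi_a$ add up to
$$\chi_a(x_N)\cdot\chi_1*\dots*\chi_{a-1}*\big(\chi_{a+1}g(\cdot,x_N)\big)*\dots*\big(\chi_Ng(\cdot,x_N)\big).$$
Residues of this expression in $x_N$ lie in $\Sloc$.

Consider \eqref{shuffle} for $s*F$. The terms with $N\in A$ have no pole at a constant value of $x_N$. In the terms with $N\in B$, the factors $g$ do not involve $x_N$. This proves the formula, and shows that $\cS$ lies in the kernel.

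Conversely, suppose that all $\partial_\chi F$ vanish. Then $F$ has no pole along any $x_N=c$ with $c\in X$. By $g$-symmetry it has none along $x_a=c$. So $F$ is a finite sum of homogeneous functions. Choose a polynomial $D$ with $D(0)=1$ and $[D]F\in\cS$. The lowest homogeneous component of $F$ is that of $[D]F$, so it lies in $\cS$. We subtract it and repeat.
\end{proof}

\subsection{Weight functions}
Let $U^-\subset U$ be generated by the $f_{i,k}$. Let $U_\le$ and $U_>$ be its intersections with the negative and the positive standard Borel subalgebra. They contain the $f_{i,k}$ with $k\le0$ and with $k>0$ respectively. Homogeneous elements of $U_>$ of nonzero weight have positive loop degree. We use the following results, in which rational functions are expanded in the region $|x_1|\gg\dots\gg|x_N|\gg1$.

\begin{theorem}[{\cite[Sections 2--4]{EKP}}]\label{ekp}
The multiplication $U_\le\otimes U_>\to U^-$ is bijective. Define $P:U^-\to U_>$ by $P(f_1f_2)=\varepsilon(f_1)f_2$, and put
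$$\mathbf P(x_1,\dots,x_N)=P\big(f(x_1)\cdots f(x_N)\big).$$
\begin{itemize}
\item[a)] In each weight and loop degree, every coordinate of $P$ is the Drinfeld pairing with a polynomial in the $e_{i,k}$. Equivalently, every coordinate of a homogeneous component of $\mathbf P$ lies in $\cS$.
\item[b)] The \emph{weight functions} $W_z=\mathbf P\,\Omega$, with values in $V(z)$, satisfy
\begin{equation}\label{coprod}
W_{(z,z')}=W_{z'}*[\psi_{z'}]W_z .
\end{equation}
Here the values of $W_z$ and $W_{z'}$ are placed in their respective tensor factors.
\end{itemize}
\end{theorem}

The equivalence in a) is the formula for the pairing: $e_{\chi_1}\cdots e_{\chi_N}$ pairs with $f(x_1)\cdots f(x_N)$ to a nonzero multiple of $\chi_1*\dots*\chi_N$. The automorphism $x\mapsto\tau x$ commutes with $P$. Hence, for $z\in X$,
\begin{equation}\label{Wtau}
W_{\tau z}^\tau=\sigma W_z .
\end{equation}

\begin{lem}\label{weight}
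Let $V(z)$ be simple. The matrix entries of $\mathbf P$ on $V(z)$ lie in $\Sloc$, and
\begin{equation}\label{resP}
\partial_u\mathbf P=\mathbf P\,f_u\qquad(u\in\cO_m).
\end{equation}
The poles of $W_z$ lie among those of the functions $g(x_a,x_b)$, $a<b$, and on hypersurfaces $x_a=v^lz_k$, $l\in\Z$.
\end{lem}
\begin{proof}
A homogeneous element of $U^-$ of nonzero weight and loop degree $\le0$ generates a right ideal killed by $P$. Hence $\mathbf P$ is a power series in $x_2/x_1,\dots,x_N/x_{N-1},1/x_N$.

By \eqref{hf}, the $\chi$ such that $f_\chi$ vanishes on $V(z)$ form an ideal of $\cO_1$, and it has finite codimension. So there is a polynomial $D$ with $D(0)\ne0$ and $D(x)f(x)=0$ on $V(z)$. It follows that $f^+(x)=\sum_{k>0}f_{i,k}x^{-k}$ is rational, with expansion $f^+(x)-f(x)$ at $0$. Therefore $\partial_\chi f^+=f_\chi$.

The map $P$ is right $U_>$-linear. So the part of $\mathbf P$ with negative powers of $x_N$ is
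\begin{equation}\label{negpart}
\mathbf P(x_1,\dots,x_{N-1})\,f^+(x_N).
\end{equation}
Write $i_a$ for the colour of $x_a$. The series
$$\Pi=\prod_{a<b}\big(x_a-v^{-d_{i_ai_b}}x_b\big)\cdot[D]\mathbf P$$
has no negative power of $x_N$, by \eqref{negpart}, and its powers of $x_1$ are bounded above. By \eqref{ff} it is skew-symmetric under permutations of the coloured variables. Hence $\Pi$ is a polynomial, and $\mathbf P$ is rational.

Thus $[D]\mathbf P$ has finitely many homogeneous components. Their entries lie in $\cS$ by Theorem~\ref{ekp}\,a), so the entries of $\mathbf P$ lie in $\Sloc$. Moreover $\mathbf P$ is regular at $x_N=0$, so \eqref{negpart} is the sum of its principal parts at the zeros of $D(x_N)$. This gives \eqref{resP}.

To bound the poles of $W_z$ we only need $D(x)f(x)\Omega=0$. A common denominator $D$ of the components of $\psi_z$ has this property, because $D(x)f(x)\Omega$ is killed by all $e_\chi$ and $V(z)$ is simple.
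\end{proof}

\section{Conformal blocks of $\Wqt$}\label{s3}

In this section, we first define the integration. Then we show that products of screening currents are integrands of the required form.

\subsection{The master function and the cycles}
Put $\Sigma_0=J\times\bigcup_kv^\Z z_k^0$ and $\Sigma=\bigcup_{m\in\Z}\tau^m\Sigma_0$. The last union is disjoint, and we write $\lev(c)=m$ for $c\in\tau^m\Sigma_0$. We fix logarithms of $v$, $p$ and the $z^0_k$. They determine a branch of $\log x$ near each point of $\Sigma$.

Let $\bar d_{ij}$ be the average of the $d_{\sigma^mi,j}$ over $m$. There are unique numbers $\eta_{ij}$ $(i,j\in J)$, vanishing on $I\times I$, with $\eta_{\sigma i,\sigma j}=\eta_{ij}$ and $\eta_{\sigma i,j}-\eta_{ij}=d_{ij}-\bar d_{ij}$. For $x,y$ of colours $i,j$, set
$$\Gamma(x,y)=v^{-\eta_{ij}-\bar d_{ij}\log_p(x/y)}\prod_{m\ge1}\frac{1-v^{d_{i,\sigma^mj}}p^my/x}{1-v^{-d_{i,\sigma^mj}}p^my/x}.$$
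Then $\Gamma$ is invariant under $\tau\times\tau$, and
\begin{equation}\label{gamma}
\Gamma(\tau x,y)=g(x,y)\Gamma(x,y),\qquad\Gamma(x,\tau y)=g(x,\tau y)^{-1}\Gamma(x,y).
\end{equation}
Define $\Gamma'$ in the same way from $d'$. It satisfies \eqref{gamma} with $\psi$ in place of $g$. For $z\in L$, the \emph{master function} is
$$M_z(x)=\prod_{a<b}\Gamma(x_a,x_b)\prod_{a,k}\Gamma'(x_a,z_k).$$
The function $M_{z^0}$ is holomorphic and nonzero at each point of $\Sigma_0^N$.

A rational function, or a meromorphic germ at $c\in X^N$, is \emph{admissible} if its poles lie on hypersurfaces $x_a=\mathrm{const}$ and $x_a/x_b=\mathrm{const}$. For such a germ, put
$$\Res_cH=\Res_{x_1=c_1}\cdots\Res_{x_N=c_N}H\,\frac{dx_N}{x_N}\cdots\frac{dx_1}{x_1}.$$
This can be nonzero only under the following condition.
\begin{itemize}
\item[$(*)$] For each $a$, the germ $H$ has a pole along $x_a=c_a$, or along $x_a/x_b=c_a/c_b$ for some $b>a$.
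\end{itemize}

\begin{defi}
A \emph{cycle} of degree $\bN$ is a family $\theta$ of holomorphic germs at the points of $\Sigma^N\cap X^\bN$. It must be invariant under $\tau$ in each variable separately, and be supported on finitely many orbits of $\tau^{\Z^N}$. For an admissible rational function $F$, we set
$$\cI^z_\theta(F)=\sum_c\kappa^c\Res_c(\theta M_zF),\qquad\kappa^c=\prod_a\kappa(c_a)^{\lev(c_a)}.$$
\end{defi}

Apply $(*)$ for $a=N,N-1,\dots,1$. It shows that the levels of the contributing points are bounded below. So $\cI^z_\theta(F)$ is a well-defined Laurent series in $\kappa$. When the poles are simple it is a Jackson integral. Multiple poles give terms with derivatives.

\begin{lem}\label{trace}
For admissible $g$-symmetric rational functions $F$ and $G$,
$$\cI_\theta^z(F*G)=\cI^z_\theta\big(G*[\kappa\psi_z]F^\tau\big).$$
\end{lem}
\begin{proof}
In the term of \eqref{shuffle} indexed by $(A,B)$, substitute $\tau x_a$ for $x_a$, for all $a\in A$. By \eqref{gamma}, this multiplies $\kappa^cM_z$ by
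$$\prod_{a\in A}\kappa(x_a)\psi_z(x_a)\prod_{a\in A,\,b\in B,\,a<b}g(x_a,x_b)\prod_{a\in A,\,b\in B,\,b<a}g(x_b,\tau x_a)^{-1}.$$
The last product cancels the one in \eqref{shuffle}. What remains is the term of $G*[\kappa\psi_z]F^\tau$ indexed by $(B,A)$.
\end{proof}

\subsection{Screening currents and vertex operators}
The Heisenberg algebra of \cite{FR} has root generators $a_i[m]$ and weight generators $y_i[m]$, for $i\in I$ and $m\ne0$. Modes whose indices do not add up to zero commute, and
\begin{align*}
[a_i[m],a_j[-m]]&=\tfrac1m(q^m-q^{-m})(t^m-t^{-m})B_{ij}(q^m,t^m),\\
[a_i[m],y_j[-m]]&=\tfrac1m(q^{mr_i}-q^{-mr_i})(t^m-t^{-m})\delta_{ij}.
\end{align*}
Here $B_{ii}(q,t)=[r_i]_q(q^{r_i}t^{-1}+q^{-r_i}t)$, while $B_{ij}(q,t)=-[\max(r_i,r_j)]_q$ for adjacent nodes and $B_{ij}=0$ for the other pairs. Without their zero modes, the screening currents $S_i^\pm$ and the vertex operators of \cite{FR} are
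$$\mathbf S_i(x)={:}\exp\Big(\pm\sum_{m\ne0}\frac{a_i[m]x^{-m}}{p_i^{m/2}-p_i^{-m/2}}\Big){:},\quad
\mathbf V_i(z)={:}\exp\Big(\mp\sum_{m\ne0}\frac{y_i[m]z^{-m}}{p_i^{m/2}-p_i^{-m/2}}\Big){:}.$$
Choose $\gamma_i\in\C^\times$ with $\gamma_j/\gamma_i=p_{ij}^{1/2}$ for adjacent $i<j$. For points of colour $i\in I$, put $\mathbf S(x)=\mathbf S_i(\gamma_ix)$ and $\mathbf V(z)=\mathbf V_i(p_i^{1/2}\gamma_iz)$.

Let $E$ be the function on $X^\bN$ which vanishes unless all colours $i_a$ lie in $I$, and which is then equal to
$$E=\prod_{a<b,\ i_a=i_b}\frac{x_a-x_b}{x_a-v^{-d_{i_ai_a}}x_b}\prod_{a<b,\ i_a>i_b}g(x_a,x_b).$$

\begin{prop}\label{ope}
We have $E\in\cS$. If all the $x_a$ and $z_k$ have colours in $I$, then
$$\mathbf S(x_1)\cdots\mathbf S(x_N)\ {:}\prod_k\mathbf V(z_k){:}\ =\ \mathrm{const}\cdot M_z^\circ\,E\,\mathbf O_z,\qquad
\mathbf O_z={:}\prod_a\mathbf S(x_a)\prod_k\mathbf V(z_k){:}.$$
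The constant is nonzero, and $M_z^\circ$ is $M_z$ without its power prefactors. On these components of $X^\bN$, the matrix elements of $\mathbf O_z$ in the Fock space span the symmetric Laurent polynomials.
\end{prop}
\begin{proof}
Let $1_i\in\cO_1$ be the indicator function of the colour $i$. By the symmetrization identity \cite[III (1.4)]{Ma}, $E$ is a nonzero multiple of $1_1^{*N_1}*\dots*1_\ell^{*N_\ell}$.

Consider the logarithms of the contractions of $\mathbf S_i(x)$ with $\mathbf S_i(y)$, with $\mathbf S_j(y)$ for $j\ne i$, and with $\mathbf V_j(y)$. Put $Q=p_{ij}^m$ and $T=v^{-m}$, where $j=i$ in the first case. For either sign, the commutation relations show that their coefficients of $(y/x)^m/m$ are
$$-1+\frac{T^{d_{ii}}-QT^{-d_{ii}}}{1-Q},\qquad Q^{1/2}\,\frac{T^{d_{ij}}-T^{-d_{ij}}}{1-Q},\qquad Q^{1/2}\,\frac{T^{d'_{ij}}-T^{-d'_{ij}}}{1-Q}.$$
On the other hand, by \eqref{fold}, the infinite product in $\Gamma$ for colours $i,j\in I$ is
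$$\Gamma^\circ(x,y)=\frac{(p_{ij}v^{d_{ij}}y/x;p_{ij})_\infty}{(p_{ij}v^{-d_{ij}}y/x;p_{ij})_\infty}.$$
So the contraction of $\mathbf S(x)$ with $\mathbf S(y)$ equals $\Gamma^\circ(x,y)$ times
$$\frac{x-y}{x-v^{-d_{ii}}y}\ \text{ if }i=j,\qquad 1\ \text{ if }i<j,\qquad v^{d_{ij}}g(x,y)\ \text{ if }i>j.$$
Similarly, the contraction of $\mathbf S(x)$ with $\mathbf V(z)$ is the infinite product in $\Gamma'(x,z)$. This proves the formula.

The matrix elements of $\mathbf O_z$ are symmetric Laurent polynomials, and the vacuum one is $1$. The commutator with $y_i[m]$ multiplies $\mathbf O_z$ by a nonzero multiple of $\sum_{i_a=i}x_a^m$ plus a constant. So the span of the matrix elements is stable under multiplication by all power sums.
\end{proof}

On a Fock module, the zero modes contribute powers of the $z_k$ and the factor
$$\prod_ax_a^{\mu_{i_a}}\prod_{a<b}x_a^{-2\bar d_{i_ai_b}\log_pv},$$
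where the $\mu_i$ are affine coordinates of the highest weight. Indeed, if $t=q^\beta$, the exponent $-2\bar d_{ij}\log_pv$ equals $\beta C_{ij}/r_j$ for the sign $+$ and $r_iC_{ij}/\beta$ for the sign $-$, as in \cite{FR}. Up to powers of the $z_k$, this factor is $M_z/M_z^\circ$ times $\prod_ax_a^{\lambda_{i_a}}$, where $\lambda_i-\mu_i$ is a constant. Near $\Sigma$, the function $x^{\lambda_i}$ is $(p^{\lambda_i})^{\lev}$ times a $\tau$-invariant germ. Thus $\kappa_i=p^{\lambda_i}$ encodes the highest weight, and we arrive at the following definition.

\begin{defi}
Suppose that the colours of $z^0$ lie in $I$. The \emph{conformal block} of a cycle $\theta$ is the family of matrix elements of
$$\Phi_\theta(z)=\cI_\theta^z(E\,\mathbf O_z),$$
for $z\in L$ with colours in $I$. We denote by $\mathcal B[\bN]$ the $\KK$-span of the blocks of degree $\bN$.
\end{defi}

So a block is an integral of $N_i$ screening currents of each colour $i$, in the presence of the vertex operators. As in \cite{AFO}, the choice of a contour includes a periodic weight, and summing residues gives a series in $\kappa$. The normal ordering of the vertex operators only removes a scalar function of $z$.

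\section{Integral solutions of the qKZ equations}\label{s4}

In this section, we replace $E\,\mathbf O_z$ by the weight function. We put
$$\Psi_\theta(z)=\cI^z_\theta(W_z),\qquad w_\theta=\sum_{c\in\Sigma_0^N}\Res_c(\theta M_{z^0}W_{z^0})\in V(z^0)[\bN].$$

\begin{theorem}\label{solutions}
\begin{itemize}
\item[a)] Each $\Psi_\theta$ is a solution of \eqref{qkz}.
\item[b)] $\Psi_\theta(z^0)$ is a power series in $\kappa$ with constant term $w_\theta$. Every vector of $V(z^0)[\bN]$ is of the form $w_\theta$.
\end{itemize}
Consequently the system \eqref{qkz} is compatible, and $\Sol[\bN]$ is spanned by the $\Psi_\theta$ and has dimension $\dim V(z^0)[\bN]$.
\end{theorem}
\begin{proof}
\textit{a)} The master function is symmetric in the $z_k$, so $\Psi_\theta$ is defined for all their orderings. A module map that preserves highest vectors also preserves weight functions. Hence exchanging two neighbouring arguments of $\Psi_\theta$ amounts to applying the $R$-matrix. In view of the formula for $\cK_k$, it remains to prove that
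\begin{equation}\label{cyclic}
\Psi_\theta(z',\tau z_k)=(\kappa\sigma)_k\,\Psi_\theta(z_k,z'),
\end{equation}
where $z'$ is the list of the other points. Here tensor factors are identified by their labels.

Put $\tilde z=\tau z_k$. By \eqref{gamma}, $M_{(z',\tilde z)}=[\psi_{\tilde z}^{-1}]M_z$. We use \eqref{coprod}, then Lemma~\ref{trace} together with \eqref{Wtau} and $\psi_{\tilde z}^\tau=\psi_{z_k}$:
$$\Psi_\theta(z',\tilde z)=\cI^z_\theta\big([\psi_{\tilde z}^{-1}]W_{\tilde z}*W_{z'}\big)=\cI^z_\theta\big(W_{z'}*[\kappa\psi_{z'}]\sigma W_{z_k}\big).$$
By \eqref{coprod} again, this is the right side of \eqref{cyclic}.

\textit{b)} By Lemma~\ref{weight}, the poles of $M_{z^0}W_{z^0}$ lie on hypersurfaces $x_a=v^lp^mx_b$ with $a<b$, or $x_a=v^lp^mz^0_k$, where $m\ge0$. By $(*)$, all contributing levels are nonnegative. This proves the first claim.

Let $u\in\cO_N$ be supported on $X^\bN$. Only finitely many points contribute to $\partial_uW_{z^0}$, and they lie in $\Sigma_0^N$. Take $\theta=u/M_{z^0}$ at these points, and extend it by $\tau$-invariance and by zero. Then $w_\theta=f_u\Omega$ by \eqref{resP}.

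Finally, the $\cK_k$ are invertible, so a solution is determined by its value at $z^0$. By b), the values $\Psi_\theta(z^0)$ span $V(z^0)[\bN]\otimes\KK$.
\end{proof}

\section{The correspondence}\label{s5}

In this section, we compare $\Psi_\theta$ with $\Phi_\theta$. First we reduce any integrand of a block to a weight function. Then we prove that the block determines the solution.

\subsection{The space of integrands}
Let $z_k/z_l\notin v^\Z$ for $k\neq l$, and write $V=V(z)$. For $\xi\in V^*$ put $W_\xi=\langle\xi,W_z\rangle$. Define
$$\cF_z=\cS*[\psi_z]\cS .$$
This space is spanned by the functions $\Sym\big(u\prod_{a>m}\psi_z(x_a)\big)$ with $u\in\cO_N$. It contains $\cS$ and is stable under multiplication by the $\Lambda_N$.

\begin{prop}\label{free}
\begin{itemize}
\item[a)] The map $s\otimes\xi\mapsto s*W_\xi$ is an isomorphism $\cS\otimes V^*\to\cF_z$.
\item[b)] For $F\in\cF_z$, define $\bar F\in V^*$ by $F-W_{\bar F}\in\cS_+*\cF_z$. Then the map $F\mapsto\bar F$ sends $[\psi_z]\cS$ onto $V^*$.
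\end{itemize}
\end{prop}
\begin{proof}
Let $\Ann_m=\{u\in\cO_m: f_u\Omega=0\}$. By \eqref{hf} it is a $\Lambda_m$-module. Let $\cF'$ be the space of $F\in\Sloc$ killed by $\partial_u$ for all $m$ and all $u\in\Ann_m$. For $F\in\cF'$ in $N$ variables, define $\bar F\in V^*$ by $\langle\bar F,f_u\Omega\rangle=\partial_uF$ for $u\in\cO_N$, and by zero on the other weight spaces.

By Lemma~\ref{weight}, $W_\xi\in\cF'$ and $\overline{W_\xi}=\xi$. By Lemma~\ref{partial}, $\cS*\cF'\subset\cF'$, and $\overline{s*F}=0$ for $s\in\cS_+$.

\textit{Step 1: if $F\in\cF'$ and $\chi\in\cO_1$, then $F*\psi_z\chi\in\cF'$ and $\overline{F*\psi_z\chi}=\bar F\circ e_\chi$.} We have
\begin{equation}\label{right}
F*\psi_z\chi=\sum_aF(\dots\widehat{x_a}\dots)\,\chi(x_a)\psi_z(x_a)\prod_{b>a}g(x_a,x_b).
\end{equation}
For $u\in\cO_m$, the relations \eqref{ef} give $e_\chi f_u\Omega=f_{u'}\Omega$, where
$$u'=\sum_a\Big(\oint_{|x_a|\gg1}-\oint_{|x_a|\ll1}\Big)\,u\,\chi(x_a)\psi_z(x_a)\prod_{b>a}g(x_a,x_b)\,\frac{dx_a}{2\pi\sqrt{-1}\,x_a}\ \in\cO_{m-1}.$$
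The integrals include a sum over the colour of $x_a$. Now apply $\partial_u$ to \eqref{right}.

Consider a term in which $x_a$ is among the last $m$ variables. After the residues in the $x_b$ with $b>a$ are taken, all poles in $x_a$ are at constant points. Their residues add up to the difference of the two circle integrals, and these integrals commute with the previous residues. So these terms contribute $\partial_{u'}F$.

In each other term, expand the product of the $g(x_a,x_b)$ over the last $m$ variables $x_b$ at $x_a=\infty$. The term becomes a series whose coefficients are multiples of functions $\partial_{\varphi u}F$ with $\varphi\in\Lambda_m$.

If $u\in\Ann_m$, then $u'\in\Ann_{m-1}$ and $\varphi u\in\Ann_m$, so everything vanishes. If $m$ is the total number of variables, only $\partial_{u'}F$ occurs. This proves Step 1.

As $1\in\cF'$, we obtain $\cF_z\subset\cF'$. Let $\Omega^*$ be the covector dual to $\Omega$. Since $V$ is simple, the covectors $\Omega^*\circ e_{\chi_1}\cdots e_{\chi_N}$ span $V^*$. So $[\psi_z]\cS$ maps onto $V^*$.

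\textit{Step 2.} Choose a weight basis $f_{u_\alpha}\Omega$ of $V$, with $u_\alpha\in\cO_{m_\alpha}$. Let $F^\alpha\in\cF'$ be any functions of $m_\alpha$ variables such that the $\bar F^\alpha$ form the dual basis. We claim that the $F^\alpha$ form a basis of the left $\cS$-module $\cF'$.

By Lemma~\ref{partial},
$$\partial_{u_\beta}(s*F^\alpha)=\delta_{\alpha\beta}\,s\qquad\text{whenever }m_\beta\ge m_\alpha .$$
Applying this with $m_\beta$ maximal in a relation proves independence. Now let $F\in\cF'$ be nonzero, and let $m$ be maximal such that $\partial_uF\ne0$ for some $u\in\cO_m$. For $m_\alpha=m$, the function $\partial_{u_\alpha}F$ is killed by all $\partial_\chi$, so it lies in $\cS$. The difference
\begin{equation}\label{subtract}
F-\sum_{m_\alpha=m}(\partial_{u_\alpha}F)*F^\alpha
\end{equation}
is killed by all $\partial_u$ with $u\in\cO_m$. Induction on $m$ proves the claim.

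Taking $F^\alpha\in[\psi_z]\cS$ shows that $\cF'=\cF_z$. Taking the $F^\alpha$ among the $W_\xi$ gives a). The two definitions of $\bar F$ then agree, so b) holds as well.
\end{proof}

\subsection{The covectors}
By Proposition~\ref{free}, we can define an operator $T$ on $\cF_z[\kappa]$ by
$$T(W_\xi)=0,\qquad T(s*W_\xi)=W_\xi*[\kappa\psi_z]s^\tau\quad(s\in\cS_+).$$
It preserves the degree $\bN$ and vanishes at $\kappa=0$. We set
\begin{equation}\label{rho}
\boxed{\ \rho_z(F)=\overline{(1-T)^{-1}F}\in V^*[[\kappa]].\ }
\end{equation}
This definition makes sense for every $p\in\C^\times$.

\begin{prop}\label{covector}
\begin{itemize}
\item[a)] For $z\in L$, every cycle $\theta$ and every $F\in\cF_z$,
$$\cI_\theta^z(F)=\langle\rho_z(F),\Psi_\theta(z)\rangle .$$
\item[b)] If $F\in\cF_z$ depends rationally on $(z,p)$, then $\rho_z(F)$ is rational in $(z,p,\kappa)$. Its Taylor coefficients in $\kappa$ are regular wherever $F$ is regular and $z_k/z_l\notin v^\Z$ for all $k\neq l$.
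\end{itemize}
\end{prop}
\begin{proof}
Fix the number of variables. Let $\cF^{(m)}$ and $\cS^{(m)}$ consist of the elements of $\cF_z$ and $\cS$ which, in each variable, are $O(x_a^m)$ at $\infty$ and $O(x_a^{-m})$ at $0$. These spaces are finite-dimensional, because their elements have a common denominator. Take $m$ so large that $F$ and all the $W_\xi$ satisfy these bounds.

The functions $g$ and $\psi_z$ are bounded at $0$ and $\infty$. So the bounds are preserved by $*$, by $[\psi_z]$, by $s\mapsto s^\tau$ and by the $\partial_u$. The procedure \eqref{subtract} then shows that $\cF^{(m)}$ is spanned by the $s*W_\xi$ with $s\in\cS^{(m)}$. Hence $T$ preserves $\cF^{(m)}[\kappa]$, and $(1-T)^{-1}$ is a finite matrix rational in $\kappa$.

Lemma~\ref{trace} gives $\cI^z_\theta((1-T)G)=\langle\bar G,\Psi_\theta(z)\rangle$ for all $G$. Taking $G=(1-T)^{-1}F$ proves a).

By homogeneity and \eqref{coprod}, the numerators of the functions $s*W_\xi$ over the common denominator are Laurent polynomials in $z$. When $s$ and $\xi$ run over bases, they are independent at every $z$ with $z_k/z_l\notin v^\Z$. By Cramer's rule, the coordinates of $F$ and the entries of $T$ in this basis are rational and regular there. This proves b).
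\end{proof}

\begin{rem}
The proof of a) uses only the identity of Lemma~\ref{trace}. So any integration prescription with this shift invariance gives a linear form on $\cF_z$ determined by its value on $W_z$. By Theorem~\ref{solutions}, such a form is a linear combination of the $\cI^z_\theta$. In this sense other contours give no new blocks.
\end{rem}

\begin{example}
Take a single screening current, of colour $i$, so that $E=1_i$. Suppose that $m$ of the vertex operators have colour $i$. On this colour $\psi_z=v^{md_{ii}/2}+W_{\Omega^*\circ e_{i,0}}$, and $\psi_z=1$ on the rest of its orbit. Hence
$$\rho_z(E)=\frac{\kappa_i^{\nu_i}}{1-v^{md_{ii}/2}\kappa_i^{\nu_i}}\ \Omega^*\circ e_{i,0}.$$
\end{example}

\subsection{The main theorem}

\begin{theorem}\label{main}
For either sign, there is a unique $\KK$-linear isomorphism
$$\Sol[\bN]\longrightarrow\mathcal B[\bN]$$
sending $\Psi_\theta$ to $\Phi_\theta$ for every cycle $\theta$. If $\varphi$ is a matrix element of $\mathbf O_z$, the corresponding matrix element of the image of $\Psi$ is
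\begin{equation}\label{corr}
\big\langle\rho_z(\varphi E),\Psi(z)\big\rangle .
\end{equation}
The covector $\rho_z(\varphi E)$ is rational in $z$ and $\kappa$.
\end{theorem}
\begin{proof}
We have $\varphi E\in\cS\subset\cF_z$. By Proposition~\ref{covector}, the linear map \eqref{corr} sends $\Psi_\theta$ to $\Phi_\theta$, and its covectors are rational. The $\Psi_\theta$ span $\Sol[\bN]$, so this map is unique and its image is $\mathcal B[\bN]$. It remains to prove injectivity.

We work at $z=z^0$ and write $M=M_{z^0}$. Choose cycles $\theta_\alpha$ such that the $w_{\theta_\alpha}$ form a basis of $V[\bN]$. The $\Psi_{\theta_\alpha}$ then form a basis of $\Sol[\bN]$. Let $\theta=\sum\lambda_\alpha\theta_\alpha$ with $\lambda_\alpha\in\C[[\kappa]]$, and assume that $\Phi_\theta(z^0)=0$. We extend all notation linearly in $\theta$. We must prove that $w_\theta=\sum\lambda_\alpha w_{\theta_\alpha}$ vanishes.

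\textit{Step 1: localization.} By Proposition~\ref{ope}, $\cI^{z}_\theta(\varphi E)=0$ for all $\varphi\in\Lambda_N$. Each coefficient of this series depends on finite jets of $\varphi$ at finitely many points. Symmetric Laurent polynomials realize arbitrary symmetric jets along finitely many $\mathfrak S_N$-orbits, and $\kappa^c$ is constant on each orbit. Hence
\begin{equation}\label{local}
\sum_{c\in O}\Res_c(\theta ME\varphi)=0
\end{equation}
for every $\mathfrak S_N$-orbit $O\subset\Sigma^N\cap X^\bN$ and every symmetric holomorphic germ $\varphi$ along $O$.

\textit{Step 2: changing the levels.} For an admissible germ $H$ at a point of $\Sigma^N\cap X^\bN$, put
$$\mathcal J(H)=\sum_{\pi\in\mathfrak S_N}\Res\big(\theta M\cdot\pi(H/M)\big).$$
Each residue is taken at the permuted point where the germ $\pi(H/M)$ lives. The action $H\mapsto M\cdot\pi(H/M)$ is given by the same formula as before, with $g$ replaced by
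$$\Theta(x,y)=g(x,y)\,\frac{\Gamma(x,y)}{\Gamma(y,x)}.$$
By \eqref{gamma}, $\Theta$ is invariant under $\tau$ in each variable separately. So is $\theta$. Therefore
\begin{equation}\label{Jinv}
\mathcal J(H\circ\tau^m)=\mathcal J(H)\qquad\text{for all }m\in\Z^N,
\end{equation}
where $\tau^m=(\tau^{m_1},\dots,\tau^{m_N})$.

\textit{Step 3: separating the points.} Let $u\in\cO_N$ and $c\in\Sigma_0^N\cap X^\bN$. Let $H$ be the germ of $M\cdot[\psi_z]u$ at $c$. Choose $0<m_1<\dots<m_N$ such that all colours of $c'=\tau^mc$ lie in $I$.

For $a<b$, the function $\Gamma(\tau^{m_a}x_a,\tau^{m_b}x_b)=\Gamma(x_a,\tau^{m_b-m_a}x_b)$ is holomorphic and nonzero at $c$. Also
$$\Gamma'(\tau^{m_a}x_a,z_k)=\Gamma'(x_a,z_k)\prod_{l=0}^{m_a-1}\psi(\tau^lx_a,z_k),$$
and only the factor with $l=0$ can have a zero or a pole at $c$. So $M\circ\tau^m$ and $[\psi_z]M$ differ by a unit at $c$. Put $H'=H\circ\tau^{-m}$. Then $H'/M$ is holomorphic at $c'$.

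The levels of the $c'_a$ are distinct. Hence $E$ and all $g(x_a,x_b)$ are units along the $\mathfrak S_N$-orbit of $c'$. It follows that $\Sym(H'/M)=E\varphi$ for a holomorphic germ $\varphi$ along this orbit. This germ is symmetric, being a ratio of $g$-symmetric ones. By \eqref{Jinv} and \eqref{local}, we get $\mathcal J(H)=\mathcal J(H')=0$.

\textit{Step 4: conclusion.} Summing over $c$, we obtain
$$\sum_{c\in\Sigma_0^N}\Res_c(\theta MF)=0\qquad\text{for all }F\in[\psi_z]\cS .$$
As in Theorem~\ref{solutions}\,b), the same sum for $\theta_\alpha$ is the constant term of $\cI^z_{\theta_\alpha}(F)$. By Proposition~\ref{covector}\,a), that term is $\langle\bar F,w_{\theta_\alpha}\rangle$. Thus $\langle\bar F,w_\theta\rangle=0$ for all $F\in[\psi_z]\cS$. Proposition~\ref{free}\,b) gives $w_\theta=0$.
\end{proof}

\begin{cor}\label{count}
For the sign $+$, let $j_1,\dots,j_n\in I$ be the colours of the vertex operators. Consider the tensor product of the fundamental $U_t({}^L\widehat\g)$-modules with these labels. Then $\dim\mathcal B[\bN]$ is the multiplicity in it of the weight obtained by subtracting $N_i$ simple roots of each colour $i$ from the highest weight.
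\end{cor}
\begin{proof}
By Theorems~\ref{solutions} and~\ref{main}, $\dim\mathcal B[\bN]=\dim V(z^0)[\bN]$. The affine algebra ${}^L\widehat\g$ is the one attached to $(\fa,\sigma)$. By \cite{He}, the character of each of its fundamental modules is obtained from that of the corresponding $U_t(\widehat\fa)$-module by identifying the nodes in each $\sigma$-orbit.
\end{proof}

\begin{example}
Let $\g=C_\ell$, with $n$ vertex operators of colour $1$. Summing over $\bN$, there are $(2\ell+2)^n$ independent blocks. The ordinary qKZ system of $\widehat{{}^L\g}=B_\ell^{(1)}$ with these labels has rank $(2\ell+1)^n$, so it cannot produce them all.
\end{example}

\section{The limits $q\to1$ and $q\to\epsilon$}\label{s6}

In this section, the sign is $+$, the parameter $t$ is as before, and $p=q^2$ is a root of unity. We fix a generic $z\in X^n$ with colours in $I$, and a degree $\bN$. Write $V=V(z)[\bN]$, and let $\cF$ be the part of $\cF_z$ supported on $X^\bN$.

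Every $\tau$-orbit in $X$ is now finite. Its size $o(x)$ depends only on the colour of $x$. With $o=o(z_k)$, we define the \emph{Hamiltonians}
$$\cH_k=\cK_k(\tau_k^{o-1}z)\cdots\cK_k(\tau_kz)\,\cK_k(z)\in\operatorname{End}(V)[\kappa].$$

Let $\Lambda$ be the ring of symmetric Laurent polynomials on $X^\bN$. Let $\Lambda^\tau$ be the subring of those invariant under $\tau$ in each variable. Its points are the configurations of $N_i$ points on the $i$-th component of $X/\tau$, and each component is a copy of $\C^\times$. So $\Lambda^\tau$ is generated by the coefficients of $\ell$ monic polynomials and the inverses of their constant terms. These are the \emph{Baxter polynomials}.

Write $\psi=\alpha/\beta$, with $\alpha(x,y)=(1-vx/y)^{\delta_{ij}}$ and $\beta(x,y)=(v-x/y)^{\delta_{ij}}$. The elements
$$A_k=\prod_a\prod_{m=1}^{o}\alpha(x_a,\tau^mz_k),\qquad B_k=\prod_a\prod_{m=1}^{o}\beta(x_a,\tau^mz_k)$$
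of $\Lambda^\tau$ are, up to constants, two values of a Baxter polynomial.

Let $\mathbb L$ be an algebraic closure of $\C(\kappa)$. A point $x\in X^\bN(\mathbb L)$ is \emph{nondegenerate} if the $x_a$ lie in distinct $\tau$-orbits, and all $\psi(\tau^mx_a,z_k)$ and $g(\tau^mx_a,x_b)$, $a\ne b$, are finite and nonzero.

\begin{theorem}\label{bethe}
\begin{itemize}
\item[a)] The formula $\rho_z(\varphi F)=\rho_z(F)\circ\widehat\varphi$ defines an action $\varphi\mapsto\widehat\varphi$ of $\Lambda^\tau$ on $V\otimes\C(\kappa)$. The operators $\widehat A_k$ are invertible, and $\cH_k=\widehat A_k^{-1}\widehat B_k$.
\item[b)] A nondegenerate point $x$ lies in the joint spectrum of $\Lambda^\tau$ if and only if
\begin{equation}\label{bae}
\prod_{m=0}^{o(x_a)-1}\Big(\kappa(x_a)\,\psi_z(\tau^mx_a)\prod_{b\ne a}g(\tau^mx_a,x_b)\Big)=1\qquad\text{for all }a.
\end{equation}
Its eigenspace is then a line. It is spanned by $\sum_y\mu(y)W_z(y)$, where $y$ runs over the finite set $O=\{\tau^mx:m\in\Z^N\}$, and $\mu$ is determined by $\mu(x)=1$ and
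\begin{equation}\label{mu}
\mu(\dots,\tau y_a,\dots)=\mu(y)\,\kappa(y_a)\psi_z(y_a)\prod_{b>a}g(y_a,y_b)\prod_{b<a}g(\tau y_a,y_b).
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
\textit{a)} For $s\in\cS$ and $F\in\cF_z$, we claim that
\begin{equation}\label{rhotrace}
\rho_z\big(s*F-F*[\kappa\psi_z]s^\tau\big)=0 .
\end{equation}
For fixed $t$ and $z$, the previous sections apply to all but countably many $q$ in the unit disc. For these $q$, the claim follows from Lemma~\ref{trace}, Proposition~\ref{covector}\,a) and Theorem~\ref{solutions}. Each Taylor coefficient in $\kappa$ of the left side is a Laurent polynomial in $p$. So \eqref{rhotrace} holds for every $p$.

Let $\mathcal N\subset\cF\otimes\C(\kappa)$ be spanned by the differences in \eqref{rhotrace} of degree $\bN$. For $G=(1-T)^{-1}F$ we have $F=G-TG\equiv W_{\bar G}$ modulo $\mathcal N$. Since $\rho_z(W_\xi)=\xi$, the map $\rho_z$ induces an isomorphism
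\begin{equation}\label{coinv}
\big(\cF\otimes\C(\kappa)\big)/\mathcal N\simeq V^*\otimes\C(\kappa).
\end{equation}
The ring $\Lambda^\tau$ is generated by the sums $\sum_a\chi(x_a)$ with $\chi^\tau=\chi$. Multiplication by such a sum is a derivation of $*$, and it commutes with $s\mapsto[\kappa\psi_z]s^\tau$. So it preserves $\mathcal N$, and the action is well defined.

At $\kappa=0$ we have $\rho_z(F)=\bar F$, and hence $\widehat\varphi\,f_u\Omega=f_{\varphi u}\Omega$. By \eqref{ef}, each eigenvalue of this operator is a value $\varphi(c)$, where $\psi_z\prod_ag(\cdot,c_a)$ is a joint eigenvalue of $\phi^\pm$ on $V$. By \cite[Theorem 4.1 and Lemma 6.1]{FM}, each $c_a$ has the form $v^mz_l$ with $m>0$. Therefore $A_k(c)\ne0$, and $\widehat A_k$ is invertible.

To compute $\cH_k$, keep the integer $o$ fixed and let $p$ be generic again. Put $z'=\tau_k^oz$ and
$$\alpha_1=\prod_{m=1}^{o}\alpha(\cdot,\tau^mz_k),\qquad\alpha_0=\prod_{m=0}^{o-1}\alpha(\cdot,\tau^mz_k).$$
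Define $\beta_1$ and $\beta_0$ likewise. Then $M_{z'}=[\beta_1/\alpha_1]M_z$ and $\alpha_0\beta_1\psi_{z'}=\alpha_1\beta_0\psi_z$. The second equality shows that $[\alpha_0\beta_1]\cF_{z'}\subset\cF_z$. The first gives $\cI_\theta^{z'}([\alpha_0\alpha_1]F)=\cI^z_\theta([\alpha_0\beta_1]F)$. By Proposition~\ref{covector}\,a) and Theorem~\ref{solutions},
$$\rho_{z'}\big([\alpha_0\alpha_1]F\big)\circ\cH_k=\rho_z\big([\alpha_0\beta_1]F\big)\qquad\text{for }F=\langle\xi,W_{z'}\rangle.$$
By Proposition~\ref{covector}\,b), we may specialize $p$ to our root of unity. There $z'=z$ and $\alpha_0=\alpha_1$. We get $\widehat A_k^2\cH_k=\widehat A_k\widehat B_k$, which proves a).

\textit{b)} Extend scalars to $\mathbb L$. By \eqref{coinv}, the vectors $w\in V$ correspond bijectively to the linear forms $\cI$ on $\cF$ that kill $\mathcal N$, through $w=\cI(W_z)$. Let $\mathfrak m\subset\Lambda^\tau$ be the ideal of $x$. The vector $w$ is in the eigenspace of $x$ exactly when $\cI$ also kills $\mathfrak m\cF$.

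We claim that evaluation gives an isomorphism $\cF/\mathfrak m\cF\simeq\mathbb L^O$. By nondegeneracy, the elements of $\cF$ are regular on $O$, and the permutations of the points of $O$ are all distinct. So $\Sym u$ takes arbitrary values on $O$, and evaluation is surjective. Choose $F_0\in\cS$ equal to $1$ on $O$.

Suppose that $F\in\cF$ vanishes on $O$. The ratio $F/F_0$ is symmetric, so it equals $\varphi_1/\varphi_2$, where $\varphi_1,\varphi_2\in\Lambda$ take the values $0$ and $1$ on $O$. The covering $X\to X/\tau$ is unramified and the $x_a$ have distinct images. Hence $\mathfrak m\Lambda$ is the full ideal of $O$, and it contains $\varphi_1$ and $1-\varphi_2$. Thus $F=\varphi_1F_0+(1-\varphi_2)F\in\mathfrak m\cF$, as claimed.

We must therefore decide when a form $\cI(F)=\sum_{y\in O}\mu(y)F(y)$ kills $\mathcal N$. If \eqref{mu} holds, it does, by the computation in Lemma~\ref{trace}. Conversely, fix $y\in O$ and $a$. Take $\chi\in\cO_1$ equal to $1$ at $\tau y_a$ and to $0$ at all other points $\tau^mx_b$. Take $F\in\cS$ equal to $1$ at $(y_b)_{b\ne a}$ and to $0$ at its other translates. Then the equation $\cI(\chi*F)=\cI(F*\kappa\psi_z\chi^\tau)$ is exactly \eqref{mu}.

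The recursions \eqref{mu} for different $a$ commute. Indeed, this is an identity of rational functions, and it holds for generic $p$ by \eqref{gamma}. So a nonzero $\mu$ exists if and only if the multipliers around each $\tau$-orbit have product $1$. This is \eqref{bae}, and $\mu$ is then unique up to a scalar.
\end{proof}

Let us write out \eqref{bae}. We represent each orbit by a point $x_{i,a}$ of colour $i\in I$, and we denote by $j_k$ the colour of $z_k$.

\subsubsection*{The limit $q=1$} The orbit of $x=x_{i,a}$ has $r_i$ points, and we get
$$\kappa_i^{r_i}\prod_{j_k=i}\frac{vx-z_k}{x-vz_k}\ \prod_{b\ne a}\frac{v^{-2}x-x_{i,b}}{x-v^{-2}x_{i,b}}\ \prod_{j\ne i}\prod_b\left(\frac{vx-x_{j,b}}{x-vx_{j,b}}\right)^{-C_{ji}}=1 .$$
Up to normalization of the twist and of the positions, these are the folded Bethe equations of \cite{FHR}.

\subsubsection*{The limit $q=\epsilon$} Every orbit has $r$ points. A root $y$ of colour $j$ contributes to the equation of a root $x$ of colour $i$ the factor
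$$\frac{v^{-d_{ij}}x-y}{x-v^{-d_{ij}}y}\quad\text{if $\alpha_i$ and $\alpha_j$ are long},\qquad\frac{v^{-rd_{ij}}x^r-y^r}{x^r-v^{-rd_{ij}}y^r}\quad\text{otherwise.}$$
The $z_k$ contribute in the same way, with $d'$ in place of $d$. These are the Bethe equations of the twisted algebra $U_t({}^L\widehat\g)$ \cite{RW}. This completes the proof of Theorem B.

\begin{example}
Let $\g=B_2$, $q=1$ and $n=1$, with $z$ of colour $2$, the short node. Then $\fa=\mathfrak{sl}_4$ and $V(z)=\Lambda^2\C^4$. For $\bN=(1,1)$ the space $V$ has dimension $2$, and $\sigma$ exchanges its two weight vectors. So $\cH_1=\kappa\sigma$ has eigenvalues $\pm\kappa_1\kappa_2$.

For roots $x,y$ of colours $1,2$, the Bethe equations are $\kappa_1^2g(x,y)^2=1$ and $\kappa_2\psi_z(y)g(y,x)=1$. They have two solutions, on which $B_1/A_1=\psi_z(y)^{-1}=\pm\kappa_1\kappa_2$.
\end{example}

\section{Concluding remarks and perspectives}\label{s7}

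The appearance of $\fa$ agrees with the Langlands duality expected in the conformal limit. Suppose that the $R$-matrices have the usual expansion $1+\hbar\,\mathsf r+O(\hbar^2)$, where $\mathsf r$ is the trigonometric $r$-matrix of $\fa$ up to a scalar term. In $r$ successive steps of \eqref{qkz}, each pair of points then contributes $\sum_m(1\otimes\sigma^m)\mathsf r$ at first order. This is $r$ times the $r$-matrix of $\fa^\sigma={}^L\g$. So the folded qKZ equations are a deformation of the KZ equations of $\widehat{{}^L\g}$, different from the standard one.

Several questions remain open. In \cite{FHR}, the folded model is conjecturally realized on a subspace of a module for the simply-laced algebra whose fixed subalgebra is $\g$. Our model has the predicted Bethe equations and the predicted size, but we have not identified it with that subspace. Theorem~\ref{bethe} does not describe the degenerate points of the spectrum. Finally, our blocks are series in $\kappa$. It would be interesting to compute the elliptic matrices which convert them into series in the $z_k$, as elliptic stable envelopes do in \cite{AFO}.

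\end{document}
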